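\documentclass{amsart}
\usepackage{amsmath, amssymb, hyperref, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\def\R{{\mathbb R}}
\def\Exp{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\vol{{\rm vol}}

\begin{document}

\title{Exact lower deviation estimates and the extremality of the cube in Dvoretzky's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cube is the worst case in Dvoretzky's theorem, up to a logarithmic factor in the ambient dimension. If $\ell_2^k$, $k\gr3$, embeds into $\ell_\infty^m$ with distortion $D$, then it embeds with the same distortion into every normed space of dimension at least $28\,m\log m$. There is no other restriction on $k$ or $D$. For small $\varepsilon$, this determines the dimension of the $(1+\varepsilon)$-Euclidean subspace guaranteed by Dvoretzky's theorem to within one. For fixed $\varepsilon$, it gives the first two terms of the asymptotic expansion of that dimension. The proof rests on a lower deviation inequality for a rotation invariant random frame, which holds for every norm and is an equality for the $\ell_\infty$-norm. The tools are a Gaussian dimensional reduction formula and symmetric rearrangement.
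\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dvoretzky's theorem \cite{Dvo} says that every normed space of large dimension has almost Euclidean subspaces of large dimension. Since V.~Milman's proof \cite{Mil71}, its quantitative forms have been tied to the deviations of the norm of a random vector, and the bounds so obtained are tested against the space $\ell_\infty^n$. For instance, Paouris, Tikhomirov and Valettas \cite{PTV} proved that, after a linear change of variables, every norm on $\R^n$ satisfies
\begin{equation}\label{eq:PTV}
\Prob\{\|G\|\ls(1-\varepsilon)\Exp\|G\|\}\ls3\exp(-n^{c\varepsilon}),\qquad 0<\varepsilon<1/2,
\end{equation}
where $G$ is a standard Gaussian vector.\footnote{The letters $c,C$ denote positive universal constants, not always the same ones. All spaces are real and logarithms are natural. We write $|\cdot|$ for the Euclidean norm, $B_2^k$ and $S^{k-1}$ for the unit ball and sphere of $\R^k$, and $\sigma$ for the uniform probability measure on the sphere.} Up to the value of $c$, this is the behavior of the $\ell_\infty$-norm. The cube plays the same role for small ball probabilities of unconditional norms \cite{PTV} and for upper deviations \cite{PV}.

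These results point to a question about Dvoretzky's theorem itself: {\it does every normed space have Euclidean subspaces as good as those of the cube?} Say that $\ell_2^k$ {\it embeds with distortion $D$} into $X$ if some linear map $T:\R^k\to X$ satisfies $|x|/D\ls\|Tx\|\ls|x|$ for all $x$. Let $N(k,D)$ be the least $n$ such that this happens for every $n$-dimensional $X$, and let $N_\infty(k,D)$ be the least $n$ such that it happens for $\ell_\infty^n$. Obviously $N_\infty\ls N$. The problem is to reverse this inequality.

Gaussian random subspaces cannot do so. The line of work \cite{Mil71,Gor,Sch06,PV} leads to $N(k,1+\varepsilon)\ls\exp(Ck\varepsilon^{-1}\log(1/\varepsilon))$, and for such subspaces the exponential dependence on $1/\varepsilon$ is already present in the cube \cite{Sch07}. Klartag and Moshe \cite{KM} recently replaced the Gaussian matrix by a uniformly distributed contraction from $\ell_2^k$ to $X$. For $0<\varepsilon<1/2$ they obtained
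\begin{equation}\label{eq:KM}
N(k,1+\varepsilon)\ls(C/\varepsilon)^{\frac{k+1}2}\log(1/\varepsilon),\qquad
\lim_{k\to\infty}N(k,1+\varepsilon)^{1/k}=\frac{1+\varepsilon}{\sqrt{\varepsilon(2+\varepsilon)}}.
\end{equation}
In terms of $m=N_\infty(k,1+\varepsilon)$, this gives $N\ls m^{1+o(1)}$ for fixed $\varepsilon$. For fixed $k$ it gives a bound of order $m^{(k+1)/(k-1)}\log m$, which is $m^2\log m$ when $k=3$. For large distortions, the theorem of Milman and Schechtman \cite{MS} matches the cube up to a constant factor in $D$, which again amounts to a polynomial loss in the dimension. For $k=2$, a topological argument of Gromov (see \cite{Mil88}) gives $N\ls CN_\infty$. Our first main result covers all other $k$ and all distortions.

\begin{theorem}[Comparison with the cube]\label{thm:main-1}
Let $k\gr3$ and $D>1$, and suppose that $\ell_2^k$ embeds with distortion $D$ into $\ell_\infty^m$. Then $\ell_2^k$ embeds with distortion $D$ into every normed space of dimension
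\begin{equation}\label{eq:main-1}
n\gr21\,m\Big(\log k+\frac{\log m}{k}\Big).
\end{equation}
In particular, $n\gr28\,m\log m$ is sufficient.
\end{theorem}

Nothing is lost in $k$ or in $D$. With $50$ in place of $21$, the statement extends to convex bodies without central symmetry (Theorem \ref{thm:nonsym}).

A comparison of this precision calls for a deviation inequality with no unspecified constant in the exponent. For the cube, a natural random embedding is $u\mapsto(\langle u,\xi_i\rangle)_{i\ls n}$, where the $\xi_i$ are independent and uniform on $S^{k-1}$; see Gordon, Litvak, Pajor and Tomczak-Jaegermann \cite{GLPT}. Klartag and Moshe left open how to extend this construction to other norms. Our second main result provides an extension, and shows that its lower deviations are dominated exactly by those of the cube.

\begin{theorem}[Exact lower deviations]\label{thm:main-2}
Let $\|\cdot\|$ be a norm on $\R^n$ and let $k\gr3$. There is a random linear map $T:\R^k\to\R^n$ with the following properties:
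\begin{enumerate}
\item $TU$ has the same distribution as $T$ for every $U\in O(k)$.
\item Almost surely, $\|Tx\|\ls|x|$ for all $x\in\R^k$.
\item For every $u\in S^{k-1}$ and $0<t<1$,
\begin{equation}\label{eq:main-2}
\Prob\{\|Tu\|\ls t\}\ls\Prob\Big\{\max_{i\ls n}|\langle u,\xi_i\rangle|\ls t\Big\}.
\end{equation}
\end{enumerate}
For the $\ell_\infty$-norm, the construction gives equality in \eqref{eq:main-2} for every $t$.
\end{theorem}

The single inequality \eqref{eq:main-2} covers both the small ball regime and the small deviation regime. In contrast with \eqref{eq:PTV}, no position has to be chosen and there is no upper tail to control.

To express the resulting bounds, write $D=1/\cos\theta$ and let
\begin{equation}\label{eq:mu}
\mu_k(\theta):=\sigma\{u\in S^{k-1}:|u_1|\gr\cos\theta\},\qquad 0<\theta\ls\pi/2,
\end{equation}
be the measure of two antipodal caps of angular radius $\theta$. The right-hand side of \eqref{eq:main-2} at $t=\cos\theta$ is $(1-\mu_k(\theta))^n$.

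\begin{theorem}[Two-sided bounds]\label{thm:main-3}
Let $k\gr3$, $0<\theta<\pi/2$, $D=1/\cos\theta$ and $\mu=\mu_k(\theta)$. Then
\[
\frac{k}{e^2\mu}\ls N_\infty(k,D)\ls N(k,D)\ls\frac{e\,k}{\mu}\,\log\frac{\pi k}{2\theta}.
\]
\end{theorem}

For fixed $D$ the two sides differ by a factor $O(\log k)$, whereas \eqref{eq:KM} determines $N(k,D)$ up to a factor $e^{o(k)}$. In this regime the upper bound has the order $k\log k/\mu$ of the classical estimate for covering the sphere by equal caps \cite{Rog63,BW}. Any improvement of its order would therefore improve that estimate.

Finally, we return to the usual formulations of Dvoretzky's theorem. Let $k_*(n,\varepsilon)$ be the largest $k$ such that $\ell_2^k$ embeds with distortion $1+\varepsilon$ into every $n$-dimensional normed space, and let $k_\infty(n,\varepsilon)$ be the largest such $k$ for $\ell_\infty^n$. Let $d_k(X)$ be the least distortion of an embedding of $\ell_2^k$ into $X$.

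\begin{theorem}[Optimal dimension and distortion]\label{thm:main-4}
The following hold.
\begin{enumerate}
\item If $k_\infty(n,\varepsilon)\gr4$ and $\varepsilon\ls c/(\log\log n)^2$, then
\[
k_\infty(n,\varepsilon)-1\ls k_*(n,\varepsilon)\ls k_\infty(n,\varepsilon).
\]
\item For every fixed $\varepsilon>0$, both $k_*(n,\varepsilon)$ and $k_\infty(n,\varepsilon)$ equal
\[
\frac{2\log n-3\log\log n}{\log\frac{(1+\varepsilon)^2}{\varepsilon(2+\varepsilon)}}+O_\varepsilon(\log\log\log n),\qquad n\to\infty.
\]
\item If $n\to\infty$ and $k=k(n)$ satisfies $\min\{k,\log(n/k)\}/\log\log n\to\infty$, then
\[
\sup_{\dim X=n}d_k(X)-1=(1+o(1))\big(d_k(\ell_\infty^n)-1\big).
\]
\end{enumerate}
\end{theorem}

We do not know whether the logarithmic factor in \eqref{eq:main-1} is needed, and we do not prove the exact equality $N=N_\infty$.

Let us describe the argument and where its ingredients come from. We start from the model of Klartag and Moshe, but in dimension $k-2$: the restriction of $T$ to $\R^{k-2}$ is uniformly distributed among all contractions. For this model, the Rogers--Brascamp--Lieb--Luttinger inequality shows that the cube has the heaviest lower tail. We then prove that two more columns can be added so that the resulting matrix is invariant under $O(k)$. For $n=1$ this is Archimedes' theorem on the projections of the sphere. For general $n$ it follows from a dimensional reduction formula of the kind discovered by Parisi and Sourlas \cite{PS} and by Brydges and Imbrie \cite{BI}, and developed for hyperplane arrangements by Helmuth \cite{Hel}. The matching lower bound for the cube adapts the dissection method of Coxeter, Few and Rogers \cite{CFR} to caps of arbitrary radius.

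Section 2 constructs the random map and proves Theorem \ref{thm:main-2}. Section 3 treats spherical caps and sections of the cube. Section 4 contains the proofs of Theorems \ref{thm:main-1}, \ref{thm:main-3} and \ref{thm:main-4}.

\section{Lower deviations for invariant random frames}

We identify linear maps $\R^d\to\R^n$ with $n\times d$ matrices. For a compact set $Z$ which spans $\R^n$ and a compact set $A\subset\R^d$, put
\[
\cB(Z,A):=\{S\in\R^{n\times d}:S^*z\in A\ \text{for all}\ z\in Z\}.
\]
This set is compact, and $\cB(Z,B_2^d)$ is a convex body. If $K$ is a convex body with $0$ in its interior and $Z=K^\circ$ is its polar, then $\cB(Z,B_2^d)=\{S:S(B_2^d)\subset K\}$. This is the body used in \cite{KM}.

We shall use the following approximation twice. Choose finite spanning sets $Z_1\subset Z_2\subset\cdots\subset Z$ whose union is dense in $Z$. Then
\begin{equation}\label{eq:approx}
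\text{the compact sets $\cB(Z_l,A)$ decrease to $\cB(Z,A)$ as $l\to\infty$.}
\end{equation}

\subsection{A rearrangement inequality}

For a compact set $A\subset\R^d$ of positive volume, let $A^\#$ be the centered closed Euclidean ball of the same volume. We need the case of indicator functions in \cite[Theorem 3.4]{BLL}; see also \cite{Rog57}.

\begin{theorem}[Rogers; Brascamp--Lieb--Luttinger]\label{thm:BLL}
Let $A_1,\dots,A_N\subset\R^d$ be compact sets of positive volume and let $(z_{ji})$ be a real $N\times n$ matrix. Then
\[
\int_{(\R^d)^n}\prod_{j=1}^N{\bf 1}_{A_j}\Big(\sum_{i=1}^nz_{ji}y_i\Big)\,dy\ls
\int_{(\R^d)^n}\prod_{j=1}^N{\bf 1}_{A_j^\#}\Big(\sum_{i=1}^nz_{ji}y_i\Big)\,dy.
\]
\end{theorem}

\begin{corollary}\label{cor:void}
Let $S$ be uniformly distributed on $\cB(Z,B_2^d)$, and let $A\subset B_2^d$ be a compact set of positive volume. Then
\[
\Prob\{S^*Z\subset A\}\ls\Big(\frac{\vol(A)}{\vol(B_2^d)}\Big)^n.
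\]
\end{corollary}

\begin{proof}
Write $A^\#=\rho B_2^d$. If $y_1,\dots,y_n$ are the rows of $S$, then $S^*z=\sum_iz_iy_i$. For finite $Z$, Theorem \ref{thm:BLL} therefore gives
\[
\vol\,\cB(Z,A)\ls\vol\,\cB(Z,\rho B_2^d)=\rho^{nd}\,\vol\,\cB(Z,B_2^d).
\]
By \eqref{eq:approx}, the same holds for compact $Z$. Finally, $\rho^d=\vol(A)/\vol(B_2^d)$.
\end{proof}

\begin{remark}
In \cite{KM} the lower tail is estimated by the Brunn--Minkowski inequality. Rearrangement appears there for another purpose, and is applied to the body in $\R^n$. Here we rearrange in $\R^d$.
\end{remark}

\subsection{Dimensional reduction}

Let $z_1,\dots,z_N$ span $\R^n$. For $I\subset\{1,\dots,N\}$ with $|I|=n$, let $\Delta_I$ be the square of the determinant of the vectors $(z_j)_{j\in I}$. On functions of $r=(r_1,\dots,r_N)$, consider the differential operator
\[
\cD:=\sum_{|I|=n}\Delta_I\prod_{j\in I}\Big(-\frac{\partial}{\partial r_j}\Big).
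\]
The next lemma is the form of dimensional reduction that we need; compare \cite{BI,Hel}. A similar expansion of a determinant into minors occurs in Royen's proof of the Gaussian correlation inequality \cite{Roy}.

\begin{lemma}\label{lem:reduction}
Let $F$ be a finite linear combination of functions $r\mapsto e^{-\langle\lambda,r\rangle}$ with $\lambda\in(0,\infty)^N$. Then, for every $r\in[0,\infty)^N$,
\[
\int_{\R^n}\int_{\R^n}(\cD F)\Big(\big(r_j+\langle x,z_j\rangle^2+\langle y,z_j\rangle^2\big)_{j\ls N}\Big)\,dx\,dy=\pi^nF(r).
\]
\end{lemma}

\begin{proof}
By linearity we may take $F(r)=e^{-\langle\lambda,r\rangle}$. The matrix $Q=\sum_j\lambda_jz_jz_j^*$ is positive definite. The Cauchy--Binet formula gives $\det Q=\sum_I\Delta_I\prod_{j\in I}\lambda_j$, so $\cD F=(\det Q)F$. The integral is thus
\[
F(r)\,\det Q\,\Big(\int_{\R^n}e^{-\langle Qx,x\rangle}\,dx\Big)^2=\pi^nF(r).\qedhere
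\]
\end{proof}

Archimedes' theorem states that the first $d$ coordinates of a uniform point of $S^{d+1}$ are uniformly distributed in $B_2^d$. The lemma leads to an analogue for matrices.

\begin{theorem}\label{thm:archimedes}
Let $Z$ be a compact set which spans $\R^n$, let $d\gr1$, and put $k=d+2$. There is a random $n\times k$ matrix $T$ such that:
\begin{enumerate}
\item $TU$ has the same distribution as $T$ for every $U\in O(k)$;
\item the matrix formed by the first $d$ columns of $T$ is uniformly distributed on $\cB(Z,B_2^d)$;
\item $T\in\cB(Z,B_2^k)$ almost surely.
\end{enumerate}
\end{theorem}

\begin{proof}
Call a probability measure on $\R^{n\times d}$ {\it extendable} if it is the law of the first $d$ columns of a random matrix satisfying (1).

\smallskip
\noindent{\it Step 1: a weak limit of extendable probability measures is extendable.} Under (1), every column has the law of the first one. Hence, if a sequence of extendable measures converges weakly, their extensions form a tight family. Any weak limit point of the extensions satisfies (1) and has the required marginal.

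\smallskip
\noindent{\it Step 2: smooth densities.} Suppose that $Z=\{z_1,\dots,z_N\}$ is finite. For $l\gr1$ and $s\gr0$, set
\[
g_l(s):=\sum_{l/e\ls i\ls l}\binom li e^{-is}(1-e^{-s})^{l-i}.
\]
This is the probability of at least $l/e$ successes in $l$ independent trials with success probability $e^{-s}$. Thus $g_l$ is nonnegative and nonincreasing, and it is a polynomial in $e^{-s}$ without constant term. Markov's inequality gives $g_l(s)\ls e^{1-s}$. By the law of large numbers, $g_l(s)\to{\bf 1}_{[0,1]}(s)$ for every $s\neq1$.

The function $F_l(r)=\prod_jg_l(r_j)$ satisfies the assumption of Lemma \ref{lem:reduction}. Moreover, since each term of $\cD$ differentiates at most once in each variable,
\[
\cD F_l(r)=\sum_{|I|=n}\Delta_I\prod_{j\in I}\big(-g_l'(r_j)\big)\prod_{j\notin I}g_l(r_j)\gr0,\qquad r\in[0,\infty)^N.
\]
Define nonnegative functions on $\R^{n\times d}$ and on $\R^{n\times k}$ by
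\[
p_l(S):=F_l\big((|S^*z_j|^2)_{j\ls N}\big),\qquad
\widetilde p_l(T):=\pi^{-n}(\cD F_l)\big((|T^*z_j|^2)_{j\ls N}\big).
\]
Clearly $\widetilde p_l(TU)=\widetilde p_l(T)$ for $U\in O(k)$. If $T$ is obtained from $S$ by appending the columns $x$ and $y$, then
\[
|T^*z_j|^2=|S^*z_j|^2+\langle x,z_j\rangle^2+\langle y,z_j\rangle^2.
\]
By Lemma \ref{lem:reduction}, integrating $\widetilde p_l$ over $x$ and $y$ gives $p_l$. Also $p_l(S)\ls e^N\exp(-\sum_j|S^*z_j|^2)$, and this bound is integrable because $Z$ spans $\R^n$. So the probability measure with density proportional to $p_l$ is extendable.

\smallskip
\noindent{\it Step 3: passage to the limit.} The sets $\{S:|S^*z_j|=1\}$ are null. By dominated convergence, $p_l$ tends in $L^1$ to the indicator of $\cB(Z,B_2^d)$. By Step 1, the uniform measure on $\cB(Z,B_2^d)$ is extendable for finite $Z$. By \eqref{eq:approx} and Step 1 again, it is extendable for compact $Z$. This proves (1) and (2).

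For $u\in S^{k-1}$, the vector $Tu$ has the law of the first column of $T$. By (2), $\max_{z\in Z}|\langle Tu,z\rangle|\ls1$ almost surely. Applying this to a countable dense set of vectors $u$ proves (3).
\end{proof}

\subsection{From dimensional reduction to lower deviations}

For a convex body $K$ with $0$ in its interior, let $\|x\|_K=\max_{z\in K^\circ}\langle x,z\rangle$ be its gauge. The following statement contains Theorem \ref{thm:main-2}.

\begin{theorem}\label{thm:lower}
Let $K\subset\R^n$ be a convex body with $0$ in its interior, let $k\gr3$, and let $T$ be given by Theorem \ref{thm:archimedes} for $Z=K^\circ$. Put $\kappa=1$ if $K=-K$, and $\kappa=1/2$ otherwise. Then almost surely $\|Tx\|_K\ls|x|$ for all $x$, and
\[
\Prob\{\|Tu\|_K\ls\cos\theta\}\ls\big(1-\kappa\mu_k(\theta)\big)^n,\qquad u\in S^{k-1},\quad0<\theta<\pi/2.
\]
Equality holds for $K=[-1,1]^n$.
\end{theorem}

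\begin{proof}
The first assertion follows from Theorem \ref{thm:archimedes}(3). By invariance we may take $u=e_1$. Let $S$ consist of the first $d=k-2$ columns of $T$. Put
\[
A=\{y\in B_2^d:|y_1|\ls\cos\theta\}\ \text{ if }K=-K,\qquad A=\{y\in B_2^d:y_1\ls\cos\theta\}\ \text{ otherwise}.
\]
Since $\|Te_1\|_K=\max_{z\in K^\circ}\langle e_1,S^*z\rangle$, the event in question is $\{S^*K^\circ\subset A\}$. By the classical theorem of Archimedes, $\vol(A)/\vol(B_2^d)=1-\kappa\mu_k(\theta)$. Corollary \ref{cor:void} now gives the inequality.

For the cube, $K^\circ={\rm conv}\{\pm e_i\}$. The rows of $S$ are then independent and uniform in $B_2^d$, and the event says that all of them lie in $A$. This gives equality.
\end{proof}

\section{Euclidean sections of the cube}

\subsection{Spherical caps}

In polar coordinates, for $k\gr2$,
\begin{equation}\label{eq:cap}
\mu_k(\theta)=b_k\int_0^\theta\sin^{k-2}\alpha\,d\alpha
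=b_k\sin^{k-1}\theta\int_0^1\frac{s^{k-2}\,ds}{\sqrt{1-s^2\sin^2\theta}}.
\end{equation}
The constant $b_k$ is determined by $\mu_k(\pi/2)=1$, and Wallis' formula gives $c\sqrt k\ls b_k\ls C\sqrt k$. We record some elementary consequences.

\begin{lemma}\label{lem:caps}
Let $k\gr2$ and $0<\theta\ls\pi/2$.
\begin{enumerate}
\item $\mu_k(\lambda\theta)\gr\lambda^{k-1}\mu_k(\theta)$ for $0<\lambda\ls1$. In particular, $\mu_k(\theta)\gr(2\theta/\pi)^{k-1}$.
\item The ratio $\mu_k(\theta)/\sin^{k-1}\theta$ is increasing in $\theta$, and hence at most $1$.
\item $\mu_{k+1}(\theta)\ls\mu_k(\theta)\sin\theta$.
\item $\mu_k(\theta)\gr\frac12\sin^{2(k-1)}\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\sin(\lambda\alpha)\gr\lambda\sin\alpha$, and (2) is immediate from \eqref{eq:cap}.

The ratio in (2) is the mean of the nonincreasing function $s\mapsto\sqrt{(1-s^2)/(1-s^2\sin^2\theta)}$ under the probability density $b_ks^{k-2}(1-s^2)^{-1/2}$ on $(0,1)$. Passing from $k$ to $k+1$ multiplies this density by an increasing function, so the mean does not increase. This is (3).

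For (4), let $u$ be uniform on $S^k$ and write $u=(\sqrt{1-u_{k+1}^2}\,v,u_{k+1})$, where $v$ is uniform on $S^{k-1}$. The first $k-1$ coordinates of $u$ form a vector of length $R=\sqrt{1-u_{k+1}^2}\sqrt{1-v_k^2}$. By Archimedes' theorem, $\Prob\{R\ls\sin^2\theta\}=\sin^{2(k-1)}\theta$. On this event one of the two factors of $R$ is at most $\sin\theta$. Its probability is therefore at most $\mu_{k+1}(\theta)+\mu_k(\theta)\ls2\mu_k(\theta)$.
\end{proof}

\subsection{A lower bound for the number of facets}

An embedding of $\ell_2^k$ into $\ell_\infty^m$ with distortion $1/\cos\theta$ produces a covering of $S^{k-1}$ by $m$ pairs of caps of radius $\theta$, so $m\mu_k(\theta)\gr1$. We need to gain a factor of order $k$. For coverings of Euclidean space this gain is the theorem of Coxeter, Few and Rogers \cite{CFR}. Following their idea of dissecting into simplices, we give a proof which is valid for all $\theta$.

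\begin{proposition}\label{prop:cube}
Let $k\gr2$ and $0<\theta<\pi/2$. If $\ell_2^k$ embeds with distortion $1/\cos\theta$ into $\ell_\infty^m$, then
\[
m\,\mu_k(\theta)\gr k/e^2.
\]
\end{proposition}

\begin{proof}
{\it Step 1: dissection.} There are vectors $v_1,\dots,v_m\in B_2^k$ with $\max_i|\langle x,v_i\rangle|\gr|x|\cos\theta$ for all $x$. Let $V=\{\pm v_i/|v_i|:v_i\neq0\}$, let $M$ be the cardinality of $V$, and let $P={\rm conv}\,V$. Then $P\supset(\cos\theta)B_2^k$ and $2k\ls M\ls2m$. Every point of $V$ is a vertex of $P$.

Triangulate the boundary of $P$ without adding vertices. Every $x\in\R^k$ has a unique representation $x=\sum_{v\in V}\lambda_v(x)v$ with nonnegative coefficients supported on the vertices of one simplex. The functions $\lambda_v$ are continuous and positively homogeneous, and their sum is $\|x\|_P$. For almost every $x$, exactly $k$ of them are positive. Thus
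\begin{equation}\label{eq:two-sums}
\sum_{v\in V}\sigma\{\lambda_v>0\}=k,\qquad\sum_{v\in V}\int_{S^{k-1}}\lambda_v\,d\sigma\ls\frac1{\cos\theta}.
\end{equation}

Fix $v\in V$ and a unit vector $\omega\perp v$. We claim that there is $b\in\R$ with
\begin{equation}\label{eq:hat}
\lambda_v(\omega+sv)=(s-b)_+,\qquad s\in\R.
\end{equation}
Since $\lambda_v(v)=1$, the left-hand side is positive for large $s$. If $\lambda_v(x)>0$, then changing only the coefficient of $v$ in the representation of $x$ shows that $\lambda_v(x+hv)=\lambda_v(x)+h$ for all $h\gr-\lambda_v(x)$. These two facts prove \eqref{eq:hat}. Write $b=\cot\beta$ with $\beta=\beta(v,\omega)\in(0,\pi)$. Then
\[
\lambda_v(v\cos\alpha+\omega\sin\alpha)=(\cos\alpha-\cot\beta\,\sin\alpha)_+,\qquad0<\alpha<\pi,
\]
which is positive exactly when $\alpha<\beta$. For $0<\beta<\pi$, define
\[
a(\beta):=\frac{b_k}2\int_0^\beta\sin^{k-2}\alpha\,d\alpha,\qquad
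H(\beta):=\frac{b_k}2\int_0^\beta(\cos\alpha-\cot\beta\,\sin\alpha)\sin^{k-2}\alpha\,d\alpha.
\]
Here $a(\beta)$ is the measure of a single cap of radius $\beta$. Choose $v$ uniformly in $V$, and then $\omega$ uniformly in $S^{k-1}\cap v^\perp$. In polar coordinates around $v$, \eqref{eq:two-sums} becomes
\begin{equation}\label{eq:two-means}
\Exp\,a(\beta)=\frac kM,\qquad M\,\Exp H(\beta)\ls\frac1{\cos\theta}.
\end{equation}

\smallskip
\noindent{\it Step 2: convexity.} We have $H(0+)=0$, and differentiation gives
\[
\frac{H'(\beta)}{a'(\beta)}=\psi(\beta):=\frac1{\sin^k\beta}\int_0^\beta\sin^{k-1}\alpha\,d\alpha.
\]
The function $\psi$ is increasing. This is clear on $[\pi/2,\pi)$. On $(0,\pi/2]$ it follows from the formula $\psi(\beta)=\int_0^1s^{k-1}(1-s^2\sin^2\beta)^{-1/2}ds$. Hence $H\circ a^{-1}$ is convex. Put $a_0=k/M\ls1/2$. Jensen's inequality and \eqref{eq:two-means} give
\begin{equation}\label{eq:jensen}
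\frac1{\cos\theta}\gr\frac k{a_0}H(a^{-1}(a_0))=\int_0^1k\,\psi\big(a^{-1}(sa_0)\big)\,ds.
\end{equation}

\smallskip
\noindent{\it Step 3: estimating the integral.} For $y\ls-\log2$, let $q(y):=\cos(a^{-1}(e^y))$. As the distribution function of a log-concave density, $a$ is log-concave. So $y\mapsto a^{-1}(e^y)$ is convex and increasing, with values in $(0,\pi/2]$. It follows that $q$ is concave and decreasing, and that $1/q$ is convex on $(-\infty,-\log2)$.

Let $\beta\ls\pi/2$. On $[0,\beta]$ the sine increases and the cosine decreases. Chebyshev's integral inequality, followed by Jensen's inequality and $\int_0^1\log s\,ds=-1$, yields
\begin{align*}
\frac1{k\psi(\beta)}=\frac{\int_0^\beta\cos\alpha\,\sin^{k-1}\alpha\,d\alpha}{\int_0^\beta\sin^{k-1}\alpha\,d\alpha}
&\ls\frac{\int_0^\beta\cos\alpha\,\sin^{k-2}\alpha\,d\alpha}{\int_0^\beta\sin^{k-2}\alpha\,d\alpha}\\
&=\int_0^1q(\log a(\beta)+\log s)\,ds\ls q(\log a(\beta)-1).
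\end{align*}
Insert this in \eqref{eq:jensen} and use the convexity of $1/q$:
\[
\frac1{\cos\theta}\gr\int_0^1\frac{ds}{q(\log a_0+\log s-1)}\gr\frac1{q(\log a_0-2)}.
\]
Since $\cos\theta=q(\log a(\theta))$, we get $a(\theta)\gr e^{-2}a_0$. Thus $\mu_k(\theta)=2a(\theta)\gr2k/(e^2M)\gr k/(e^2m)$.
\end{proof}

\section{Applications to asymptotic geometric analysis}

\subsection{A randomized Dvoretzky theorem}

To pass from one direction to all directions, we use the fact that a contraction which is small at one point of the sphere is small on a cap around it. This step parallels the net arguments in \cite{GLPT,KM}.

\begin{proposition}\label{prop:random}
Let $K,k,T,\kappa$ be as in Theorem \ref{thm:lower}. For $0<\delta<\theta<\pi/2$,
\begin{equation}\label{eq:random-1}
\Prob\Big\{\min_{u\in S^{k-1}}\|Tu\|_K\ls\cos\theta\Big\}\ls\frac{\exp(-\kappa n\mu_k(\theta-\delta))}{\kappa\mu_k(\delta)}.
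\end{equation}
In particular, if $\mu=\mu_k(\theta)$ satisfies
\begin{equation}\label{eq:condition}
\kappa n\mu>e\Big((k-1)\log k+\log\frac1{\kappa\mu}\Big),
\end{equation}
then with positive probability $|x|\cos\theta\ls\|Tx\|_K\ls|x|$ for all $x\in\R^k$.
\end{proposition}

\begin{proof}
Suppose that $\|Tu_0\|_K\ls\cos\theta$ for a unit vector $u_0$. Let $u\in S^{k-1}$ make an angle $\alpha\in(0,\delta]$ with $u_0$. Continue the great circle from $u_0$ through $u$ to the point $w$ at angle $\theta$ from $u_0$. Then $u\sin\theta=u_0\sin(\theta-\alpha)+w\sin\alpha$. Since $\|Tw\|_K\ls1$,
\[
\|Tu\|_K\ls\frac{\sin(\theta-\alpha)\cos\theta+\sin\alpha}{\sin\theta}=\cos(\theta-\alpha)\ls\cos(\theta-\delta).
\]
If $K=-K$, the same holds near $-u_0$. So, on the event in \eqref{eq:random-1},
\[
\sigma\{u:\|Tu\|_K\ls\cos(\theta-\delta)\}\gr\kappa\mu_k(\delta).
\]
By Fubini's theorem and Theorem \ref{thm:lower}, the left-hand side has expectation at most $(1-\kappa\mu_k(\theta-\delta))^n$. Markov's inequality gives \eqref{eq:random-1}.

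Now take $\delta=\theta/k$. By Lemma \ref{lem:caps}(1), $\mu_k(\theta-\delta)\gr(1-1/k)^{k-1}\mu\gr\mu/e$ and $\mu_k(\delta)\gr k^{1-k}\mu$. Under \eqref{eq:condition}, the right-hand side of \eqref{eq:random-1} is therefore less than $1$.
\end{proof}

\subsection{Comparison with the cube}

In this subsection and the next, $K$ is the unit ball of a norm, so $\kappa=1$.

\begin{proof}[Proof of Theorem \ref{thm:main-1}]
Let $D=1/\cos\theta$ and $\mu=\mu_k(\theta)$. Proposition \ref{prop:cube} gives $\mu\gr k/(e^2m)$. As $\log k>1$,
\begin{equation}\label{eq:entropy}
(k-1)\log k+\log(1/\mu)\ls(k-2)\log k+2+\log m\ls k\log k+\log m.
\end{equation}
On the other hand, \eqref{eq:main-1} and $21>e^3$ give
\[
n\mu\gr21e^{-2}(k\log k+\log m)>e(k\log k+\log m).
\]
So \eqref{eq:condition} holds, and Proposition \ref{prop:random} provides the embedding. For the last assertion, $3\ls k\ls m$ implies $\log k+k^{-1}\log m\ls\frac43\log m$.
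\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-3}]
The lower bound is Proposition \ref{prop:cube}. By Lemma \ref{lem:caps}(1), condition \eqref{eq:condition} holds whenever
\[
n>(k-1)\,\frac e\mu\log\frac{\pi k}{2\theta}.
\]
Since $\frac e\mu\log\frac{\pi k}{2\theta}>1$, the least such integer $n$ does not exceed the asserted upper bound.
\end{proof}

\begin{remark}
The logarithm in Theorem \ref{thm:main-1} can be exchanged for an exponentially small error in the distortion. Suppose that $\ell_2^k$, $k\gr3$, embeds with distortion $1/\cos\theta$ into $\ell_\infty^m$. Let $L>0$ and $\delta=\frac\pi2\exp(-L/e^2)$, and assume $\theta+\delta<\pi/2$. Then $\ell_2^k$ embeds with distortion $1/\cos(\theta+\delta)$ into every normed space of dimension $n\gr Lm$. Indeed, apply \eqref{eq:random-1} with $\theta+\delta$ in place of $\theta$. Its numerator is at most $\exp(-Lk/e^2)$ by Proposition \ref{prop:cube}, and its denominator is at least $\exp(-L(k-1)/e^2)$ by Lemma \ref{lem:caps}(1).
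\end{remark}

\subsection{Optimal dimension and distortion}

\begin{proof}[Proof of Theorem \ref{thm:main-4}]
In (1) and (2), define $\theta$ by $\cos\theta=1/(1+\varepsilon)$ and put $s=\sin\theta$. Thus $s^2=\varepsilon(2+\varepsilon)/(1+\varepsilon)^2\ls2\varepsilon$.

\smallskip
\noindent(1). Only the first inequality needs proof. Let $k=k_\infty(n,\varepsilon)-1\gr3$. Since $n\gr4$, we may assume $s\ls1/2$ by taking $c$ small. Proposition \ref{prop:cube} in dimension $k+1$ and Lemma \ref{lem:caps}(2),(3) give
\[
\frac{k+1}{e^2}\ls n\mu_{k+1}(\theta)\ls ns\,\mu_k(\theta)\ls ns^k.
\]
In particular $k\ls C\log n$, so $\log(2k)\ls C\log\log n$. By Theorem \ref{thm:main-3} and $\theta\gr s$,
\[
N(k,1+\varepsilon)\ls\frac{ek}{\mu_k(\theta)}\log\frac{2k}s\ls n\,e^3s\log\frac{2k}s.
\]
As $s\ls\sqrt{2c}/\log\log n$, the last expression is at most $n$ when $c$ is small enough. Hence $k_*(n,\varepsilon)\gr k$.

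\smallskip
\noindent(2). For fixed $\theta$, \eqref{eq:cap} shows that $\mu_k(\theta)$ has order $s^k/\sqrt k$. By Theorem \ref{thm:main-3},
\[
c_\varepsilon\,k^{3/2}s^{-k}\ls N_\infty(k,1+\varepsilon)\ls N(k,1+\varepsilon)\ls C_\varepsilon\,k^{3/2}s^{-k}\log k,\qquad k\gr3.
\]
The number $k=k_*(n,\varepsilon)$ tends to infinity with $n$ and satisfies $N(k,1+\varepsilon)\ls n<N(k+1,1+\varepsilon)$. Therefore
\[
\log n=k\log(1/s)+\tfrac32\log k+O_\varepsilon(\log\log k).
\]
It follows that $\log k=\log\log n+O_\varepsilon(1)$. Solving for $k$ gives the formula. The same argument with $N_\infty$ applies to $k_\infty(n,\varepsilon)$.

\smallskip
\noindent(3). For large $n$ we have $ek\log n<n$, so we can define $0<\theta_0<\theta_1<\pi/2$ by
\[
\mu_k(\theta_0)=\frac k{e^2n},\qquad\mu_k(\theta_1)=\frac{ek\log n}n.
\]
The angle $\theta_1$ satisfies \eqref{eq:condition}, because $k<n$ and $1/\mu_k(\theta_1)<n$. Together with Proposition \ref{prop:cube}, this gives
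\begin{equation}\label{eq:sandwich}
\frac1{\cos\theta_0}\ls d_k(\ell_\infty^n)\ls\sup_{\dim X=n}d_k(X)\ls\frac1{\cos\theta_1}.
\end{equation}
Put $x_i=-\log\sin\theta_i$. Parts (2) and (4) of Lemma \ref{lem:caps} give, respectively,
\[
0<x_0-x_1\ls\frac{3+\log\log n}{k-1},\qquad x_1\gr\frac1{2(k-1)}\log\frac n{2ek\log n}.
\]
By the assumption on $k$, both $x_0-x_1$ and $(x_0-x_1)/x_1$ tend to $0$.

Let $\varphi(x)=(1-e^{-2x})^{-1/2}-1$, so that $\varphi(x_i)=1/\cos\theta_i-1$. Then
\[
0<-\frac{\varphi'(x)}{\varphi(x)}=\frac{1+\sqrt{1-e^{-2x}}}{1-e^{-2x}}\ls2+\frac1x.
\]
Hence $0<\log(\varphi(x_1)/\varphi(x_0))\ls(2+1/x_1)(x_0-x_1)\to0$. The claim follows from \eqref{eq:sandwich}.
\end{proof}

\subsection{The non-symmetric case}

Central symmetry entered the argument only through the factor $\kappa$. We conclude with the general statement.

\begin{theorem}\label{thm:nonsym}
Let $k\gr3$ and $D>1$, and suppose that $\ell_2^k$ embeds with distortion $D$ into $\ell_\infty^m$. Let $K\subset\R^n$ be a convex body with $0$ in its interior, where $n\gr50\,m(\log k+k^{-1}\log m)$. Then there are a $k$-dimensional subspace $E$ and a centered ellipsoid ${\mathcal E}\subset E$ such that
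\[
{\mathcal E}\subset K\cap E\subset D\,{\mathcal E}.
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main-1}, we may assume $\kappa=1/2$. Let $D=1/\cos\theta$, $\mu=\mu_k(\theta)$ and $W=k\log k+\log m$. Since $W\gr4\log3>5\log2$, \eqref{eq:entropy} shows that the right-hand side of \eqref{eq:condition} is at most $e(W+\log2)\ls\frac65eW$. By Proposition \ref{prop:cube}, the left-hand side is at least $25e^{-2}W>\frac65eW$. Proposition \ref{prop:random} thus yields a map $T$ with $|x|/D\ls\|Tx\|_K\ls|x|$ for all $x$. This map is injective, and we take $E=T(\R^k)$ and ${\mathcal E}=T(B_2^k)$.
\end{proof}

\end{document}
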